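\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Bes}{\dot B^{-1}_{\infty,\infty}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Universal dynamics and strange attractors for the unforced Navier--Stokes equations\\ at small Reynolds number}

\vspace*{0.6cm}

\begin{minipage}{13.5cm}
\footnotesize {\bf Abstract.} We consider freely decaying solutions of
$$
u_t-\Delta u+u\cdot\nabla u+\nabla\mathfrak p=0,\qquad {\rm div}\,u=0
$$
in the Euclidean plane, and ask which dynamics they can have modulo the parabolic scaling. Let $F$ be any diffeomorphism of a closed manifold $M$. We construct one discretely self-similar datum that generates a family of smooth solutions parametrized by $M$, on which the scaling acts as a diffeomorphism arbitrarily $C^r$-close to $F$. The family attracts an open set of almost periodic data as $t\to\infty$. The norms of the solutions in $\Bes$, as well as $\sqrt t\,\|u(t)\|_\infty$, can be made arbitrarily small for all times. In particular, free decay can be governed by a hyperbolic strange attractor at arbitrarily small Reynolds number, and it need not have a linear final period.
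\end{minipage}
\end{center}

\section{Introduction}

This paper is about the long time dynamics of the Navier--Stokes equations (NS) without external force,
\begin{align}\label{NS}
u_t-\Delta u+u\cdot\nabla u+\nabla\mathfrak p=0,\qquad {\rm div}\,u=0 .
\end{align}
Here $u$ is the velocity, $\mathfrak p$ is the pressure and $x\in\R^2$. A planar solution is also a solution in $\R^n$ for every $n\ge3$. All our solutions are mild: with $\mathbb P$ the Leray projection,
\begin{align}\label{mild}
u(t)=e^{(t-s)\Delta}u(s)-\int_s^te^{(t-\tau)\Delta}\mathbb P\,{\rm div}(u\otimes u)(\tau)\,d\tau .
\end{align}

Viscosity dissipates energy, so recurrence can only be expected modulo the scaling symmetry
$$
(\mathcal R_\lambda u)(t,x)=\lambda u(\lambda^2t,\lambda x).
$$
A datum is \emph{discretely self-similar} ($\lambda$-DSS) if $\lambda u_0(\lambda x)=u_0(x)$. In that case $\mathcal R_\lambda$ acts on the set of solutions with datum $u_0$, and for $\lambda>1$ its iterates describe their behaviour as $t\to\infty$. The scale invariant spaces
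$$
L^2\subset\dot B^{2/p-1}_{p,\infty}\subset BMO^{-1}\subset\Bes\qquad(2\le p<\infty)
$$
end with the largest critical space, which we norm by $\|u\|_{\Bes}=\sup_{s>0}\sqrt s\,\|e^{s\Delta}u\|_\infty$. We measure the Reynolds number by
$$
{\rm Re}(u,t)=\|u(t)\|_{\Bes}+\sqrt t\,\|u(t)\|_\infty .
$$
The first term controls velocity times length at every length scale.

There are two classical pictures of turbulent motion. Ruelle and Takens \cite{RT} proposed that it is governed by strange attractors. In the theory of free decay, on the other hand, one assumes that the flow becomes self-preserving \cite{KH}, and that it becomes linear once the Reynolds number is small \cite{BT}. The problem we address is \emph{which dynamical systems actually occur as attractors of $\mathcal R_\lambda$}, and in particular whether unforced NS can have a strange attractor in this sense.

The known convergence theorems support the second picture. Gallay and Wayne \cite{GW} proved that planar flows with integrable vorticity approach an Oseen vortex. Planchon \cite{Pl} showed that self-similar asymptotics of small solutions in $\R^3$ are decided by the heat flow. For large data, Jia and \v Sver\'ak \cite{JS} proposed that self-similar solutions bifurcate. See \cite{AGKR,GLX} for large planar self-similar and DSS solutions, and \cite{MM} for a renormalization viewpoint. Coiculescu and Palasek \cite{CP} obtained two smooth solutions from one datum in $BMO^{-1}$, and further non-uniqueness theorems at critical regularity are in \cite{CDP,Fu,CLY,HQSZ}. These theorems concern the multiplicity of solutions, rather than prescribed or attracting dynamics.

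Complicated dynamics is known in other settings. The preprint \cite{chaos} constructs a transverse homoclinic orbit for \emph{forced} NS on the torus. Tao \cite{Tao} raised the question of universality for the Euler equations, and Torres de Lizaur \cite{TdL} approximately embedded arbitrary finite dimensional dynamics in Euler flows on curved manifolds of high dimension. Steady NS flows with Turing complete particle paths exist for special metrics \cite{DGMP}. Finally, rescaled solutions of unforced NS can oscillate chaotically when the oscillation is written into the datum at spatial infinity \cite{CDW}. That effect is already present for the heat equation, and it disappears when the large scales of the datum are fixed and self-similar.

For small data the following result is the benchmark.

\begin{thm}\label{KT} {\rm (Koch--Tataru \cite{KT})}
If $u_0$ is divergence free and sufficiently small in $BMO^{-1}$, then NS has a global solution with datum $u_0$, which is unique in a small ball for the norm
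$$
\sup_{t>0}\sqrt t\,\|u(t)\|_\infty+\sup_{x,R}\Big(|B(x,R)|^{-1}\int_0^{R^2}\!\!\int_{B(x,R)}|u|^2\Big)^{1/2}.
$$
\end{thm}

This norm is scale invariant, so the small solution of a $\lambda$-DSS datum is a fixed point of $\mathcal R_\lambda$. One might expect the dynamics to remain simple whenever ${\rm Re}(u,t)$ is small. We show that it can be essentially arbitrary.

\begin{thm}\label{main} {\rm (Universality)}
Let $F$ be a smooth diffeomorphism of a closed manifold $M$, let $r\ge2$ be an integer, let $\mathcal N$ be a $C^r$ neighbourhood of $F$, and let $\varepsilon>0$. There exist $\lambda>1$, $t_0>0$, a diffeomorphism $G\in\mathcal N$, a divergence free $\lambda$-DSS datum $u_0$ with $\|u_0\|_{\Bes}\le\varepsilon$, and solutions $u_p$, $p\in M$, smooth on $(0,\infty)\times\R^2$ and almost periodic in $x$, such that:
\begin{itemize}
\item[\rm(i)] $u_p(t)\to u_0$ in $\mathscr S'$ as $t\to0$, and $\sup_{t>0}{\rm Re}(u_p,t)\le\varepsilon$;
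\item[\rm(ii)] $p\mapsto u_p(t_0)$ is a $C^r$ embedding of $M$ in $\Bes$;
\item[\rm(iii)] $\mathcal R_\lambda u_p=u_{G(p)}$ for every $p\in M$.
\end{itemize}
\end{thm}

The next theorem shows that the same dynamics governs an open set of data. This set contains smooth bounded data, for which the solution is classical and unique.

\begin{thm}\label{attr} {\rm (Attraction)}
In Theorem \ref{main} one can also find a Banach space $X$ of almost periodic functions with absolutely convergent Fourier series, a finite dimensional space $E\subset X$ of trigonometric polynomials, an open set $\mathcal U\subset X$, a $C^1$ map $\Theta:\mathcal U\to M$ and $C,\kappa>0$ with the following properties. The data
\begin{align}\label{basin}
u^w(t_0)=e^{t_0\Delta}u_0+\nabla^\perp w,\qquad w\in\mathcal U,
\end{align}
include all the $u_p(t_0)$. They generate global solutions $u^w$, and for $t\ge2t_0$,
\begin{align}\label{conv}
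{\rm Re}(u^w,t)\le\varepsilon,\qquad \sqrt t\,\|u^w(t)-u_{\Theta(w)}(t)\|_\infty\le Ct^{-\kappa}.
\end{align}
The restriction of $D\Theta(w)$ to $E$ is surjective for every $w\in\mathcal U$.
\end{thm}

The space $X$ is defined in \eqref{norms}. It contains all smooth mean zero functions that are periodic with respect to a certain lattice. By the two theorems, every structurally stable diffeomorphism occurs on an attractor, up to topological conjugacy. This covers the Plykin and Smale--Williams attractors. We spell out the Anosov case, writing $\mathcal M$ for the spatial mean.

\begin{cor}\label{chaoscor} {\rm (A strange attractor)}
Let $F$ be a hyperbolic automorphism of $\mathbb T^2$ and let $\mathcal N$ be small. Then $\mathcal R_\lambda$ on $\{u_p\}$ is topologically conjugate to $F$. There are $c>0$ and a probability measure $\mu_{\rm SRB}$ on $\mathbb T^2$ such that for every $w\in\mathcal U$:
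\begin{itemize}
\item[\rm(a)] there are arbitrarily small $v\in E$ with
$$\limsup_{t\to\infty}\,t\,\mathcal M|u^{w+v}(t)-u^w(t)|^2\ge c;$$
\item[\rm(b)] for almost every $v\in E$ with $w+v\in\mathcal U$, and every continuous $\phi:\Bes\to\R$,
$$
\lim_{n\to\infty}\frac1n\sum_{k=1}^n\phi\big((\mathcal R_\lambda^ku^{w+v})(t_0)\big)=\int\phi(u_p(t_0))\,d\mu_{\rm SRB}(p).
$$
\end{itemize}
\end{cor}

We work with stream functions, $u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$ with $\psi=\sum_{\xi\neq0}\widehat\psi(\xi)e^{{\rm i}\xi\cdot x}$, and put $[\psi]=\|\nabla\psi\|_{\Bes}$. Then $[\psi]\le\sum|\widehat\psi(\xi)|$ and $[e^{t\Delta}\psi]\le[\psi]$. The vorticity equation becomes
\begin{align}\label{psi}
\psi_t-\Delta\psi=B(\psi,\psi),\qquad \widehat{B(\phi,\psi)}(\zeta)=\sum_{\xi+\eta=\zeta}b(\xi,\eta)\widehat\phi(\xi)\widehat\psi(\eta),
\end{align}
where $\zeta\ne0$ and, with $\omega=\zeta/|\zeta|$ and $\xi\wedge\eta=\xi_1\eta_2-\xi_2\eta_1$,
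\begin{align}\label{symbol}
b(\xi,\eta)=\frac{(\xi\wedge\eta)(|\eta|^2-|\xi|^2)}{2|\zeta|^2}
=\frac{(\xi\wedge\omega)(\eta\cdot\omega)+(\eta\wedge\omega)(\xi\cdot\omega)}2 .
\end{align}
In particular $|b(\xi,\eta)|\le|\xi||\eta|$. We need the standard local theory for bounded data; see \cite{KNSS}.

\begin{prop}\label{local}
There is $c_0>0$ such that, if $\tau\|u(s)\|_\infty^2\le c_0$, then \eqref{mild} has a unique bounded solution on $[s,s+\tau]$. It is smooth for $t>s$ and satisfies $\|u(t)\|_\infty\le2\|u(s)\|_\infty$. Two such solutions satisfy $\|u(t)-\tilde u(t)\|_\infty\le2\|u(s)-\tilde u(s)\|_\infty$.
\end{prop}

The same contraction argument works with $\|u\|_\infty$ replaced by $\sum|\widehat u(\xi)|$.

The proof rests on the second iteration. A slowly modulated shear wave decays almost linearly, but it leaves behind a flow at the frequency of its modulation, which is quadratic in the wave. Two successive transfers of this kind evaluate a prescribed map $a\mapsto(\ell_1(a)^2,\dots,\ell_m(a)^2)$, with affine $\ell_i$, on finitely many Fourier coefficients. Compositions of such maps approximate $F$. A weight on the frequency lattice makes every other direction contract. The Reynolds number is made small by spreading each wave over many octaves.

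Several ingredients are known. The accumulation of small high-to-low interactions from many octaves is due to Bourgain and Pavlovi\'c \cite{BP}; see also \cite{Yo}. Wang \cite{Wa} used one high frequency with many side bands to feed many prescribed low frequencies in the second iteration. Repeating such transfers from scale to scale is the method of \cite{CP,Pa}. Our norms are weighted versions of those of Lei and Lin \cite{LL}. Realizing prescribed dynamics on an invariant manifold of a parabolic equation goes back to work such as \cite{Po}.

Section \ref{s2} contains the construction and the proof of Theorem \ref{main}. Theorem \ref{attr} and its corollary are proved in Section \ref{s3}. Section \ref{s4} compares the result with the linear theory and with smaller critical spaces.

\section{Proof of Theorem \ref{main}}\label{s2}

\subsection{Estimates on the second iteration}

We call $Q:\R^m\to\R^m$ a \emph{layer} if $Q(a)=(\ell_1(a)^2,\dots,\ell_m(a)^2)$ with real affine functions $\ell_i$.

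\begin{lem}\label{layers}
Let $P_1,\dots,P_{m_0}$ be real polynomials on $\R^{m_0}$. There are $m\ge m_0$ and layers $Q_0,\dots,Q_{J-1}$ on $\R^m$ such that
$$
Q_{J-1}\circ\dots\circ Q_0(a)=(P_1(a')^2,\dots,P_{m_0}(a')^2,0,\dots,0),\qquad a'=(a_1,\dots,a_{m_0}).
$$
\end{lem}
{\bf Proof.} Suppose that all monomials in $a'$ of degree at most $k$, including $1$, are affine functions of the current output. Since $4xy=(x+y)^2-(x-y)^2$, one more layer achieves this for degree $2k$. After finitely many layers each $P_i$ is an affine function of the output, and a last layer squares it. Pad all layers with zero components to a common size $m$. $\hfill\Box$

\medskip
Fix layers $Q_j$, $j\in\Z$, with $Q_{j+J}=Q_j$, and a radius $R\ge1$. We use two large integers, first $N$ and then $\Lambda$. The letter $K$ denotes constants that depend only on the layers and on $R$. Constants in $\lesssim$ and $O(\cdot)$ may also depend on $N$, but never on $\Lambda$. Put
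$$
\delta=\Lambda^{-1/6},\qquad t_0=\Lambda^{-1},\qquad t_1=\Lambda^3,\qquad I=[t_0,t_1].
$$
For $2\pi$-periodic functions, $\av{\cdot}_\alpha$ is the mean in the variable $\alpha$, and $\Pi_\alpha f=f-\av f_\alpha$.

\begin{lem}\label{chi}
There are real trigonometric polynomials $\chi_1,\dots,\chi_m$ with $\|\chi_i\|_\infty\le3$,
\begin{align}\label{orth}
\av{\chi_i}=0,\qquad\av{\chi_i\chi_j}=\delta_{ij},\qquad\av{\chi_i\chi_j\chi_k}=0,
\end{align}
such that each $f\in\{\chi_i,\chi_i\chi_j\}$ satisfies, with an absolute constant $C$,
\begin{align}\label{bloch}
\sup_{s>0}\sqrt s\,\|\partial_\alpha e^{s\partial_\alpha^2}f\|_\infty\le CN^{-1/2}.
\end{align}
\end{lem}
{\bf Proof.} We use the complex Riesz products of Salem and Zygmund \cite{SZ}:
$$
Z_i(\alpha)=\prod_{iN<l\le(i+1)N}\big(1+{\rm i}N^{-1/2}\cos9^l\alpha\big),\qquad
\chi_i=\frac{{\rm Im}\,Z_i}{\av{({\rm Im}\,Z_i)^2}^{1/2}} .
$$
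We have $|Z_i|\le\sqrt e$. The numbers $\sum\epsilon_l9^l$ with $\epsilon_l\in\{0,\pm1\}$ are distinct. Hence the $\chi_i$ have disjoint spectra, and the terms of first order give $\av{({\rm Im}\,Z_i)^2}\ge1/2$. Only odd frequencies occur in ${\rm Im}\,Z_i$. This proves \eqref{orth} and the uniform bound.

Each $f$ is a bounded linear combination of at most four products $\prod_lz_l(9^l\alpha)$ with at most $2N$ factors. Each $z_l$ has degree at most $2$ and satisfies $|z_l|\le1+1/N$ and $|z_l-\av{z_l}|\le3N^{-1/2}$. Omitting the arguments, write
$$
\prod_lz_l=\prod_l\av{z_l}+\sum_l\Big(\prod_{k<l}z_k\Big)(z_l-\av{z_l})\prod_{k>l}\av{z_k}.
$$
The $l$-th term is bounded by $3e^2N^{-1/2}$ and has spectrum in $\frac349^l\le|n|\le\frac949^l$. By the usual heat estimate on a dyadic annulus, the left side of \eqref{bloch} is at most
$CN^{-1/2}\sup_s\sum_l\sqrt s\,9^le^{-cs9^{2l}}\le CN^{-1/2}$. $\hfill\Box$

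\medskip
Let $D=2\max_i\deg\chi_i$. We encode and read vectors $a\in\mathbb C^m$ by
$$
\iota a=\sum_ia_i\big(\chi_i+\tfrac12(\chi_i^2-1)\big),\qquad \pi g=(\av{g\chi_i})_{i\le m}.
$$
By \eqref{orth}, $\pi\iota a=a$. For a layer $Q=(\ell_i^2)$, define $A_0,\dots,A_m$ by the following identity in $a$:
\begin{align}\label{f2}
f_2(\beta,\gamma):=\sqrt2\sum_i\ell_i(a)\chi_i(\beta)(1+\chi_i(\gamma))=A_0+\sum_{i\ge1}a_iA_i .
\end{align}
Then set
\begin{align}\label{h}
h^1(\alpha,\beta,\gamma)=-2\sum_{i\ge1}\chi_i(\alpha)A_i(\beta,\gamma),\qquad
h^2(\beta,\gamma)=A_0+\Pi_\beta\sum_{i\ge1}A_i^2 .
\end{align}
These two functions depend on $Q$ but not on $a$. Let $g(\alpha)$ have mean zero, degree at most $D$ and $\pi g=a$, and let $f_1=g+h^1$. By \eqref{orth},
$\av{f_1^2}_\alpha=\av{g^2}-4\sum a_iA_i+4\sum A_i^2$. Therefore
\begin{align}\label{algebra}
h^2-\tfrac14\Pi_\beta\av{f_1^2}_\alpha=f_2,\qquad
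\tfrac14\Pi_\gamma\av{f_2^2}_\beta=(\iota Q(a))(\gamma).
\end{align}
We will see that NS performs exactly these two operations.

Let $\theta=(1,0)$ and $\theta'=(1,1)/\sqrt2$. For $f=f(\alpha,\beta,\gamma)$ write
$$
f^\sharp(x)=f(\theta\cdot x,\ \Lambda^{-1}\theta'\cdot x,\ \Lambda^{-2}\theta\cdot x).
$$
Let $h_j^1,h_j^2$ be the functions \eqref{h} for the layer $Q_j$. Our datum is
\begin{align}\label{datum}
u_0=\nabla^\perp\Psi,\qquad\Psi=\sum_{j\in\Z}H_j,\qquad H_j(x)=(h_j^1+h_j^2)^\sharp(\Lambda^{-2j}x).
\end{align}
Here $\Psi$ is a formal Fourier series, whose gradient converges in $\mathscr S'$. Replacing $\Psi$ by $\Psi(\Lambda^2\cdot)$ shifts the sequence of layers by one. Hence $u_0$ is $\lambda$-DSS with $\lambda=\Lambda^{2J}$.

Call a trigonometric polynomial $f(\alpha,\beta,\gamma)$ of degree at most $D$ in each variable \emph{thin} if one of the three variables, its \emph{leading} variable, has the following properties. The function $f$ does not depend on earlier variables. It has mean zero in the leading variable. In that variable it is a linear combination of $1,\chi_i,\chi_i\chi_j$, whose coefficients are functions of the later variables bounded by $K$. For $|a|\le R$, the functions $\iota a$, $h^1$, $h^2$ and $f_2$ are thin.

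\begin{lem}\label{thin}
If $f$ is thin, then $[f^\sharp]\le KN^{-1/2}+O(\Lambda^{-1})$. Moreover,
$$[\Psi]\le KN^{-1/2}+O(\Lambda^{-1/2}).$$
\end{lem}
{\bf Proof.} Let $\xi$ be a frequency of $f^\sharp$, and let $\xi_0$ be the part that comes from the leading variable. Then $|\xi-\xi_0|\lesssim\Lambda^{-1}|\xi_0|$, so
$$
\sup_{s>0}\sqrt s\,\big|\xi e^{-s|\xi|^2}-\xi_0e^{-s|\xi_0|^2}\big|\lesssim\Lambda^{-1}.
$$
Up to $O(\Lambda^{-1})$ we may therefore freeze the later variables and apply \eqref{bloch}.

The series $\Psi$ is a sum of dilated thin pieces $\Psi_l$, $l\in\Z$, with frequencies comparable to $\Lambda^{-l}$. Thus $\sqrt s\,\|\nabla e^{s\Delta}\Psi_l\|_\infty\lesssim\min(x_l,x_l^{-1})$, where $x_l=\sqrt s\,\Lambda^{-l}$. Use the first assertion for the one index with $\Lambda^{-1/2}\le x_l<\Lambda^{1/2}$, and sum this bound over the others. $\hfill\Box$

\medskip
All frequencies will lie in the union of the increasing lattices
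$$
\Gamma_j=\Lambda^{-2j}(\Z\theta+\Z\Lambda\theta'),\qquad j\in\Z .
$$
Nonzero elements of $\Gamma_0$ have length at least $1$, and those outside $\Z\theta$ have length at least $\Lambda/\sqrt2$. Let $d(\xi)=\min\{j\ge0:\xi\in\Gamma_j\}$, and define
\begin{align}\label{norms}
\|w\|_X=\sum_{\xi\ne0}\delta^{-d(\xi)}|\widehat w(\xi)|,\qquad
|w|_s=\sum_{\xi\ne0}\delta^{-(d(\xi)-1)_+}|\xi|^s|\widehat w(\xi)| .
\end{align}
Until the end of Section \ref{s22} we allow complex valued functions. The weight in $|\cdot|_s$ equals $1$ on $\Gamma_1$, which contains the spectrum of every $f^\sharp$. We have
\begin{align}\label{shift}
\|w(\Lambda^2\cdot)\|_X=|w|_0,\qquad\mbox{and}\qquad |w|_0=\delta\|w\|_X\ \mbox{ if }\widehat w=0\mbox{ on }\Gamma_0 .
\end{align}
Since $d(\xi+\eta)\le\max(d(\xi),d(\eta))$, we also have $|B(\phi,\psi)|_0\le|\phi|_1|\psi|_1$. Put
$$
Y=L^2(I;|\cdot|_1),\quad Y_0=C(I;|\cdot|_0),\quad
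\mathcal B(\phi,\psi)(t)=\int_{t_0}^te^{(t-\tau)\Delta}B(\phi,\psi)\,d\tau,
$$
and give $Y\cap Y_0$ the larger of the two norms. Since $\int_0^\infty|\xi|^2e^{-2t|\xi|^2}dt=1/2$, Minkowski's inequality yields
\begin{align}
\|e^{(t-t_0)\Delta}w\|_{Y\cap Y_0}&\le|w|_0,\label{lin}\\
\|\mathcal B(\phi,\psi)\|_{Y\cap Y_0}&\le\int_I|B(\phi,\psi)|_0\,dt\le\|\phi\|_Y\|\psi\|_Y.\label{bil}
\end{align}

Take $Q=Q_0$, $|a|\le R$ and $\|g\|_\infty\le K$ in the definitions of $f_1,f_2$. Set
$$
V_k=e^{t\Delta}f_k^\sharp,\qquad
q_t=\Pi_\beta\av{(e^{t\partial_\alpha^2}f_1)^2}_\alpha,\qquad
\tilde q_t=\Pi_\gamma\av{(e^{\Lambda^{-2}t\partial_\beta^2}f_2)^2}_\beta .
$$
The function $q_t$ is a combination of the $A_i$ and the $\Pi_\beta(A_iA_j)$, and $\tilde q_t$ is a combination of the $\Pi_\gamma((1+\chi_i)(1+\chi_j))$. The coefficients are bounded by $K$, because the heat flow contracts $L^2$. So $q_t$ and $\tilde q_t$ are thin, uniformly in $t$.

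\begin{lem}\label{second}
In $Y\cap Y_0$ we have
\begin{align}
\mathcal B(V_1,V_1)&=-\tfrac14\big(e^{t\Delta}q_0^\sharp-q_t^\sharp\big)+O(\Lambda^{-1}),\label{g1}\\
\mathcal B(V_2,V_2)&=\tfrac14\big(e^{t\Delta}\tilde q_0^\sharp-\tilde q_t^\sharp\big)+O(\Lambda^{-1}).\label{g2}
\end{align}
\end{lem}
{\bf Proof.} Starting the time integral at $0$ changes each left side by $O(t_0)$, by \eqref{lin}. Let $\xi=n\theta+O(\Lambda^{-1})$ and $\eta=n'\theta+O(\Lambda^{-1})$ be frequencies of $f_1^\sharp$, so that $0<|n|,|n'|\le D$, and suppose $\zeta=\xi+\eta\ne0$. The product of their coefficients enters with the factor
\begin{align}\label{pair}
b(\xi,\eta)\int_0^te^{-(t-\tau)|\zeta|^2}e^{-\tau(|\xi|^2+|\eta|^2)}\,d\tau .
\end{align}

{\it Case} 1. Either $n+n'\ne0$, or both the $\alpha$-frequencies and the $\beta$-frequencies cancel. Then $\omega=\pm\theta+O(\Lambda^{-1})$, and \eqref{symbol} gives $b=O(\Lambda^{-1})$. As in \eqref{bil}, the pair contributes $O(\Lambda^{-1})$.

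{\it Case} 2. We have $n+n'=0$, and the $\beta$-frequencies do not cancel. Then $|\zeta|\lesssim\Lambda^{-1}$ and $\omega=\pm\theta'+O(\Lambda^{-1})$. Hence
$$
b=-n^2(\theta\wedge\theta')(\theta\cdot\theta')+O(\Lambda^{-1})=-\tfrac12n^2+O(\Lambda^{-1}).
$$
The expression \eqref{pair} equals
$$
b\,\frac{e^{-t|\zeta|^2}-e^{-t(|\xi|^2+|\eta|^2)}}{|\xi|^2+|\eta|^2-|\zeta|^2}
=-\tfrac14\big(e^{-t|\zeta|^2}-e^{-2n^2t}\big)+O\big(\Lambda^{-1}e^{-t|\zeta|^2}\big).
$$

The pairs in Case 2 are exactly those retained by $\Pi_\beta\av\cdot_\alpha$. There are $O(1)$ pairs in all, so \eqref{g1} follows. For \eqref{g2}, rescale $x$ by $\Lambda$ and $t$ by $\Lambda^2$, which preserves the unweighted norms on $(0,\infty)$. The same computation applies with $\theta$ and $\theta'$ exchanged, and this reverses the sign. $\hfill\Box$

\subsection{Estimates on the higher order terms}\label{s22}

The waves $V_k$ are not small in $Y$, so we perturb around them.

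\begin{lem}\label{stab}
For every $A>0$ there are $c_A,C_A>0$, independent of $\Lambda$, with the following property. Suppose that $L,V\in Y$, $\|V\|_Y\le A$, and that $\mathcal E=L+\mathcal B(V,V)-V$ satisfies $\|\mathcal E\|_Y\le c_A$. Then $\psi=L+\mathcal B(\psi,\psi)$ has a unique solution in $Y$. It satisfies $\|\psi-V\|_Y\le C_A\|\mathcal E\|_Y$, and it depends holomorphically on $L$.
\end{lem}
{\bf Proof.} Divide $I$ into at most $16A^2+1$ consecutive intervals $I_l$ with $\|V\|_{Y(I_l)}\le1/4$. By \eqref{bil},
$$
\|2\mathcal B(V,z)\|_{Y(I_l)}\le\tfrac12\sum_{k\le l}\|z\|_{Y(I_k)} .
$$
Solving on one interval after another shows that $1-2\mathcal B(V,\cdot)$ is invertible on $Y$, with a bound that depends only on $A$. The equation
$$z=(1-2\mathcal B(V,\cdot))^{-1}(\mathcal E+\mathcal B(z,z))$$
for $z=\psi-V$ is then solved by contraction. Invertibility holds for every $V\in Y$. Applied to the average of two solutions, it gives uniqueness. Applied to $\psi$, it gives holomorphy by the implicit function theorem. $\hfill\Box$

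\medskip
We regard $\iota a$ as a function of $x_1$, and extend $\pi$ to $X$ by $\pi w=(\mathcal M(w\chi_i(x_1)))_i$. Both maps have norm $O(1)$. Let
$$
\mathcal D_R=\{\iota a+v:\ a\in\mathbb C^m,\ |a|<R,\ \pi v=0,\ \|v\|_X<\delta\}.
$$

\begin{prop}\label{step}
Let $\Lambda$ be large and $w=\iota a+v\in\mathcal D_R$. Then
\begin{align}\label{eqstep}
\psi=e^{t\Delta}\Psi+e^{(t-t_0)\Delta}w+\mathcal B(\psi,\psi)
\end{align}
has a unique solution in $Y$. It is holomorphic in $w$, and $\|\psi\|_Y+\|\psi-e^{t\Delta}\Psi\|_{Y_0}\lesssim1$. The holomorphic map $\mathcal S_0w=(\psi(t_1)-e^{t_1\Delta}\Psi)(\Lambda^2\cdot)$ satisfies
\begin{align}\label{key}
\|\mathcal S_0w-\iota Q_0(a)\|_X\lesssim\delta^2 .
\end{align}
Moreover, for $t\in I$,
\begin{align}\label{small}
[\psi(t)]+\Big(\int_{I\cap[t/2,t]}\|\nabla\psi\|_\infty^2\,d\tau\Big)^{1/2}\le KN^{-1/2}+O(\delta).
\end{align}
\end{prop}
{\bf Proof.} Split $v=v'+v''+v'''$, where the three spectra lie in $\{n\theta:|n|\le D\}$, in the rest of $\Gamma_0$, and outside $\Gamma_0$, respectively. Then $g=\iota a+v'$ satisfies $\pi g=a$, and $|v'''|_0\le\delta^2$ by \eqref{shift}. Define $V_1,V_2$ with this $g$, and put
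$$
V_0=e^{(t-t_0)\Delta}v'',\qquad V=V_0+V_1+V_2 .
$$
By \eqref{lin}, $\|V_0\|_Y\le\delta$ and $\|V\|_Y\lesssim1$.

{\it Step} 1. {\it The linear part.} The frequencies of $H_j$ lie in $\Gamma_{j+1}$, and their lengths are between $\frac12\Lambda^{-2j-1}$ and $O(\Lambda^{-2j})$. Hence
$$
\sum_{j\ge1}\|e^{t\Delta}H_j\|_Y\lesssim\sum_{j\ge1}\delta^{-j}\Lambda^{-2j}t_1^{1/2}\lesssim\delta^2,\qquad
\sum_{j\le-1}\|e^{t\Delta}H_j\|_Y\lesssim e^{-\Lambda/4}.
$$
Also $|e^{t_0\Delta}g^\sharp-g^\sharp|_0\lesssim\Lambda^{-1}$. So the linear part $L$ of \eqref{eqstep} satisfies
\begin{align}\label{L}
L=V_0+V_1+e^{t\Delta}(h_0^2)^\sharp+O(\delta^2)\quad\mbox{in }Y.
\end{align}

{\it Step} 2. {\it The mixed terms.} By \eqref{bil}, $\mathcal B(V_0,V_0)$ has norm at most $\delta^2$. We have $|V_2|_1\lesssim\Lambda^{-1}$ and $\int_I|V_0+V_1|_1\,dt\lesssim1$, so $\mathcal B(V_0+V_1,V_2)=O(\Lambda^{-1})$.

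For $\mathcal B(V_0,V_1)$, let $\xi$ and $\eta$ be frequencies of $v''$ and $f_1^\sharp$. Integration in time gives a factor at most $|\xi|^{-2}$. If $\xi\notin\Z\theta$, then $|b|\,|\xi|^{-2}\lesssim|\xi|^{-1}\lesssim\Lambda^{-1}$. If $\xi=n\theta$ with $|n|>D$, then $|\xi+\eta|\ge1/2$, and the first formula in \eqref{symbol} gives
$$
|b|\le\frac{|\xi\wedge\eta|\,|\xi-\eta|}{2|\xi+\eta|}\lesssim\frac{n^2}\Lambda .
$$
Thus $\mathcal B(V_0,V_1)=O(\Lambda^{-1})$. Together with Lemma \ref{second}, this shows that in $Y\cap Y_0$,
\begin{align}\label{BVV}
\mathcal B(V,V)=-\tfrac14(e^{t\Delta}q_0^\sharp-q_t^\sharp)+\tfrac14(e^{t\Delta}\tilde q_0^\sharp-\tilde q_t^\sharp)+O(\delta^2).
\end{align}

{\it Step} 3. {\it The exact solution.} We have
$$
|q_t^\sharp|_1\lesssim\Lambda^{-1}e^{-2t},\qquad|\tilde q_t^\sharp|_1\lesssim\Lambda^{-2}e^{-2t/\Lambda^2},\qquad|e^{t\Delta}\tilde q_0^\sharp|_1\lesssim\Lambda^{-2}.
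$$
These three terms are therefore $O(\Lambda^{-1/2})$ in $Y$. By \eqref{algebra}, $h_0^2-\frac14q_0=f_2$. Adding \eqref{L} and \eqref{BVV} gives $L+\mathcal B(V,V)=V+O(\delta^2)$ in $Y$. Lemma \ref{stab} now provides $\psi$, with
\begin{align}\label{close}
\|\psi-V\|_Y\lesssim\delta^2 .
\end{align}
By \eqref{bil} and \eqref{BVV}, we obtain in $Y_0$
\begin{align}\label{expand}
\psi-e^{t\Delta}\Psi=e^{(t-t_0)\Delta}w-\tfrac14(e^{t\Delta}q_0^\sharp-q_t^\sharp)+\tfrac14(e^{t\Delta}\tilde q_0^\sharp-\tilde q_t^\sharp)+O(\delta^2).
\end{align}

{\it Step} 4. {\it Conclusion.} Take $t=t_1$ in \eqref{expand}. The part of $w$ with spectrum in $\Gamma_0$ has decayed exponentially in $\Lambda$, and so have the terms with $q_0$, $q_{t_1}$ and $\tilde q_{t_1}$. The part $v'''$ contributes at most $\delta^2$. Since $t_1\Lambda^{-4}=\Lambda^{-1}$, the second identity in \eqref{algebra} gives
$$
\tfrac14e^{t_1\Delta}\tilde q_0^\sharp=(\iota Q_0(a))(\Lambda^{-2}x_1)+O(\Lambda^{-1}).
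$$
Now \eqref{key} follows from \eqref{shift}.

The bound for $[\psi(t)]$ follows from \eqref{expand} and Lemma \ref{thin}. The function $f_1$ is thin up to $O(\delta)$, so
$$\sqrt\tau\,\|\nabla(V_1+V_2)(\tau)\|_\infty\le[f_1^\sharp]+[f_2^\sharp]\le KN^{-1/2}+O(\delta).$$
Since $\|\psi-V_1-V_2\|_Y\lesssim\delta$ by \eqref{close}, the rest of \eqref{small} follows. $\hfill\Box$

\medskip
The error in \eqref{key} is much smaller than the width $\delta$ of $\mathcal D_R$. This will give contraction transversally to the range of $\iota$. We turn it into an invariant manifold by the classical graph transform; cf.\ \cite{HPS}. We include the proof because our Banach space varies with $\Lambda$.

\begin{lem}\label{graph}
Given $M,F$ and $r\ge2$, there are $\eta_0,C>0$ with the following property. Let $Z$ be any real Banach space, with open unit ball $B_Z$. Let $T=(T_1,T_2):M\times B_Z\to M\times Z$ be within $\eta\le\eta_0$ of $(p,z)\mapsto(F(p),0)$ in $C^{r+1}$. Then there are $\sigma:M\to Z$ and a diffeomorphism $G$, within $C\eta$ of $0$ and of $F$ in $C^r$, such that
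$$
T(p,\sigma(p))=(G(p),\sigma(G(p))).
$$
There is also a map $\vartheta:M\times B_Z\to M$, within $C\eta$ of $(p,z)\mapsto p$ in $C^1$, such that $T^n(p,z)$ is within $C2^{-n}$ of $T^n(\vartheta,\sigma(\vartheta))$ for $n\ge0$, where $\vartheta=\vartheta(p,z)$.
\end{lem}
{\bf Proof.} In this proof $C$ depends only on $M,F,r$. If $\|\sigma\|_{C^{r+1}}\le1/2$, then $G_\sigma=T_1(\cdot,\sigma(\cdot))$ is within $C\eta$ of $F$ in $C^{r+1}$. It is therefore a diffeomorphism, whose inverse is bounded in $C^{r+1}$. The transform $\sigma^*=T_2(\cdot,\sigma(\cdot))\circ G_\sigma^{-1}$ satisfies
$$
\|\sigma^*\|_{C^{r+1}}\le C\eta,\qquad\|\sigma_1^*-\sigma_2^*\|_{C^0}\le C\eta\|\sigma_1-\sigma_2\|_{C^0}.
$$
Its iterates starting from $0$ are Cauchy in $C^0$ and bounded in $C^{r+1}$. By interpolation they converge in $C^r$ to a fixed point $\sigma$. Put $G=G_\sigma$.

Use the coordinates $(p,y)$ with $y=z-\sigma(p)$. In these coordinates $T$ is within $C\eta$ of $(G(p),0)$ in $C^2$, and equals it at $y=0$. So the difference of the two maps, and its $p$-derivative, are bounded by $C\eta\|y\|$, while its $y$-derivative is bounded by $C\eta$.

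Write $T^n=(p_n,y_n)$. Then $\|DT^n\|\le C^n$, and induction gives, after enlarging $C$,
$$
\|y_{n+1}\|_{C^1}+{\rm dist}_{C^1}(p_{n+1},G\circ p_n)\le(C\eta)^{n+1}.
$$
The maps $G^{\pm n}$ are bounded by $C^n$ in $C^2$ for $n\ge1$. Hence $\vartheta_n=G^{-n}\circ p_n$ satisfies ${\rm dist}_{C^1}(\vartheta_{n+1},\vartheta_n)\le(C\eta)^{n+1}$, again with a larger $C$. For small $\eta$, the $\vartheta_n$ converge in $C^1$ to a map $\vartheta$ within $C\eta$ of $\vartheta_0=p$. Finally, ${\rm dist}(p_n,G^n\vartheta)\le2C^n(C\eta)^{n+1}\le2^{-n}$. $\hfill\Box$

\subsection{Proof of Theorem \ref{main}}

We may assume that $\varepsilon$ is small.

{\it Step} 1. {\it The layers.} Embed $M$ in $(1,\infty)^{m_0}\subset\R^{m_0}$. Choose $0<\mu<1/2$ so that the $2\mu$-neighbourhood of $M$ is tubular, with nearest point projection $\varpi$. Fix $\eta>0$, small in terms of $M,F,r,\mu$ and $\mathcal N$. The components of $F\circ\varpi$ are positive. Approximate their square roots by polynomials in $C^{r+1}$ on the closed $\mu$-neighbourhood of $M$, and apply Lemma \ref{layers}.

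Regard $M$ as a submanifold of $\R^m$. We obtain layers such that $P=Q_{J-1}\circ\dots\circ Q_0$ is as close as we wish to $F\circ\varpi$ in $C^{r+1}$ on
$$M_\mu=\{a\in\R^m:{\rm dist}(a,M)<\mu\}.$$
Choose $R_0$ with $M_\mu\subset\{|a|<R_0/2\}$. Let $R_{j+1}=1+\sup\{|Q_j(a)|:a\in\mathbb C^m,\ |a|\le R_j\}$ and $R=\max_{j\le J}R_j$. This fixes $K$. Now choose $N$ with $KN^{-1/2}\ll\varepsilon$.

{\it Step} 2. {\it The return map.} Let $\mathcal S_j$ be the map of Proposition \ref{step} for the datum $\Psi(\Lambda^{2j}\cdot)$. For large $\Lambda$, \eqref{key} shows that it sends $\mathcal D_{R_j}$ into $\mathcal D_{R_{j+1}}$. So $\mathcal T=\mathcal S_{J-1}\circ\dots\circ\mathcal S_0$ is holomorphic on $\mathcal D_{R_0}$, and
\begin{align}\label{T}
\|\mathcal T(\iota a+v)-\iota P(a)\|_X\lesssim\delta^2 .
\end{align}
Joining the $J$ rescaled steps gives a solution $\psi^w$ of \eqref{psi} on $[t_0,\lambda^2t_0]$ with
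\begin{align}\label{return}
\psi^w(t_0)=e^{t_0\Delta}\Psi+w,\qquad\psi^w(\lambda^2t_0,\lambda\,\cdot)=e^{t_0\Delta}\Psi+\mathcal Tw .
\end{align}

Write $w=\iota a+\frac\delta2y$ with $\pi y=0$. By \eqref{T}, in these coordinates $\mathcal T(a,y)=(P(a),0)+O(\delta)$ on the complex domain $|a|<R_0$, $\|y\|_X<2$. By Cauchy's estimates, the error is $O(\delta)$ in $C^{r+1}$ on $|a|<R_0/2$, $\|y\|_X<1$. Real data give real solutions by uniqueness, and from now on all spaces are real.

{\it Step} 3. {\it The invariant manifold.} Put
$$
\mathcal U=\{\iota a+\tfrac\delta2y:\ a\in M_\mu,\ \pi y=0,\ \|y\|_X<1\}.
$$
Let $Z=\R^m\times\ker\pi$, with the larger of the two norms. Let ${\sf n}_p$ be the orthogonal projection onto the normal space of $M$ at $p$. Define $\mathcal J:M\times B_Z\to\mathcal U$ and $\mathcal K:\mathcal U\to M\times B_Z$ by
$$
\mathcal J(p,c,y)=\iota(p+\mu\,{\sf n}_pc)+\tfrac\delta2y,\qquad
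\mathcal K(\iota a+\tfrac\delta2y)=\Big(\varpi a,\frac{a-\varpi a}\mu,y\Big).
$$
Then $\mathcal J\mathcal K$ is the identity, and $\varpi(p+\mu\,{\sf n}_pc)=p$. Suppose that $P$ was chosen close enough to $F\circ\varpi$, and that $\Lambda$ is large. By Step 2, $\mathcal T\mathcal U\subset\mathcal U$, and $T=\mathcal K\mathcal T\mathcal J$ is within $\eta$ of $(F(p),0)$ in $C^{r+1}$. Note that $\mathcal JT=\mathcal T\mathcal J$. Lemma \ref{graph} gives $G\in\mathcal N$ and $w_p=\mathcal J(p,\sigma(p))$ with
\begin{align}\label{inv}
\mathcal Tw_p=w_{G(p)} .
\end{align}
The map $p\mapsto\pi w_p$ is $C^1$-close to the inclusion of $M$, so it is an embedding.

{\it Step} 4. {\it The solutions.} For $n\in\Z$ and $\lambda^{2n}t_0\le t\le\lambda^{2n+2}t_0$, put
$$
\psi_p(t,x)=\psi^{w_{G^n(p)}}(\lambda^{-2n}t,\lambda^{-n}x),\qquad u_p=\nabla^\perp\psi_p .
$$
By \eqref{return} and \eqref{inv}, the pieces agree at the junctions and (iii) holds. We have $u_p(t_0)=e^{t_0\Delta}u_0+\nabla^\perp w_p$, and $|\pi w|\lesssim[w]\le\|w\|_X$ on $X$. This gives (ii).

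The function $W(t)=\sum|\widehat{u_p}(t,\xi)|$ belongs to $L^2_{\rm loc}(0,\infty)$. Start the local theory in the norm $\sum|\widehat u|$ at a time when $W$ is finite. The local solution equals $u_p$, by the uniqueness argument of Lemma \ref{stab} without weights. It cannot blow up at a finite time $t_*$, since this would force $W(t)\ge c(t_*-t)^{-1/2}$, which is not square integrable. So $u_p$ is an almost periodic mild solution, bounded on compact time intervals, and it is smooth by Proposition \ref{local}.

Both terms on the left of \eqref{small} are scale invariant, and an interval $[t/2,t]$ meets at most two steps. For large $\Lambda$ we conclude that
$$
\|u_p(t)\|_{\Bes}+\|u_p\|_{L^2(t/2,t;L^\infty)}\ll\varepsilon\qquad(t>0).
$$
Choose $s\in[t/2,t]$ with $\sqrt t\,\|u_p(s)\|_\infty\ll\varepsilon$ and apply Proposition \ref{local}. This gives ${\rm Re}(u_p,t)\le\varepsilon$. Lemma \ref{thin} gives the bound on $u_0$.

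{\it Step} 5. {\it The initial value.} Let $z(t)=\psi_p(t)-e^{t\Delta}\Psi$. For $t\in\Lambda^{4j}I$, the rescaled $Y_0$ bound of Proposition \ref{step} gives
$$
\sum_\xi|\widehat z(t,\xi)|\lesssim1,\qquad\sum_{\xi\notin\Gamma_{j+l}}|\widehat z(t,\xi)|\lesssim\delta^l\quad(l\ge1).
$$
Nonzero elements of $\Gamma_{j+l}$ have length at least $\Lambda^{-2(j+l)}$. Let $j\to-\infty$ with $l=\lfloor|j|/2\rfloor$. Then the sum of $|\widehat z(t,\xi)|$ over any bounded set of frequencies tends to $0$. Hence $z(t)\to0$ in $\mathscr S'$ as $t\to0$, which completes the proof of (i). $\hfill\Box$

\section{Proof of Theorem \ref{attr} and Corollary \ref{chaoscor}}\label{s3}

{\bf Proof of Theorem \ref{attr}.} Take $X$ and $\mathcal U$ as above, $E=\iota(\R^m)$ and $\Theta=\vartheta\circ\mathcal K$. The derivative of $\Theta$ in $a$ differs from $D\varpi$ by at most $C\eta/\mu$. It is therefore surjective for small $\eta$.

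Since $\mathcal T\mathcal U\subset\mathcal U$, \eqref{return} continues $\psi^w$ to all $t\ge t_0$. The velocity $u^w=\nabla^\perp\psi^w$ satisfies
\begin{align}\label{orbit}
(\mathcal R_\lambda^nu^w)(t_0)=e^{t_0\Delta}u_0+\nabla^\perp\mathcal T^nw .
\end{align}
The argument of Step 4 shows that $u^w$ is smooth for $t>t_0$, and that ${\rm Re}(u^w,t)\le\varepsilon$ for $t\ge2t_0$. If $\sum|\xi||\widehat w(\xi)|<\infty$, it also identifies $u^w$ with the unique bounded mild solution starting at $t_0$.

From here on, constants may depend on $\Lambda$. Let $p=\Theta(w)$. By Lemma \ref{graph},
\begin{align}\label{phase}
\|\mathcal T^nw-w_{G^n(p)}\|_X\le C2^{-n}.
\end{align}
The map $w\mapsto u^w\in L^2(t_0,\lambda^2t_0;L^\infty)$ is holomorphic and bounded on $\mathcal D_{R_0}$. By Cauchy's estimates it is Lipschitz on the convex set $|a|<R_0/2$, $\|v\|_X<\delta/2$, which contains $\mathcal U$. Scale invariance and \eqref{phase} now give
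$$
\|u^w-u_p\|_{L^2(t/2,t;L^\infty)}\le Ct^{-\kappa},\qquad t\ge2t_0,\qquad\kappa=\frac{\log2}{2\log\lambda}.
$$
By Chebyshev's inequality there is $s\in[t/2,t]$ at which each of $\|u^w\|_\infty$, $\|u_p\|_\infty$ and $\|u^w-u_p\|_\infty$ is at most twice its root mean square on that interval. Proposition \ref{local}, applied on $[s,t]$, gives \eqref{conv}. $\hfill\Box$

\medskip\noindent
{\bf Proof of Corollary \ref{chaoscor}.} We use the following standard facts \cite{KHa,Bo}. A $C^2$ diffeomorphism $G$ that is $C^1$-close to a hyperbolic automorphism $F$ of $\mathbb T^2$ is a transitive Anosov map, topologically conjugate to $F$. Its stable manifolds have empty interior. There is $c_1>0$ such that $\limsup_n{\rm dist}(G^np,G^np')\ge c_1$ whenever $p'$ is not on the stable manifold of $p$. Finally, the forward orbit of Lebesgue almost every point is equidistributed with respect to one measure $\mu_{\rm SRB}$.

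The map $v\mapsto\Theta(w+v)$ is a $C^1$ submersion on its domain in $E$. It is therefore open, and preimages of null sets are null. Assertion (b) follows from this, \eqref{orbit}, \eqref{phase} and the compactness of $M$.

For (a), choose an arbitrarily small $v$ such that $\Theta(w+v)$ is not on the stable manifold of $\Theta(w)$. Put $z_n=\mathcal T^n(w+v)-\mathcal T^nw$. Since $p\mapsto\pi w_p$ is an embedding, \eqref{phase} gives $\limsup|\pi z_n|\ge c_2>0$, with $c_2$ independent of $w$ and $v$. The $\chi_i(x_1)$ are orthonormal, and their frequencies have length at least $1$. By Bessel's inequality, at $t=\lambda^{2n}t_0$ we get
$$
t\,\mathcal M|u^{w+v}(t)-u^w(t)|^2=t_0\,\mathcal M|\nabla z_n|^2\ge t_0|\pi z_n|^2 .
$$
This proves (a). $\hfill\Box$

\section{The heat flow and other critical spaces}\label{s4}

The dynamics above is invisible to the linear equation. All the data \eqref{basin} have the same linear asymptotics, and none of the solutions follows them.

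\begin{prop}\label{final}
For every $w\in\mathcal U$ and $s\ge t_0$,
\begin{align*}
\lim_{t\to\infty}\sqrt t\,\|e^{(t-s)\Delta}u^w(s)-e^{t\Delta}u_0\|_\infty&=0,\\
\limsup_{t\to\infty}\sqrt t\,\|u^w(t)-e^{(t-s)\Delta}u^w(s)\|_\infty&>0 .
\end{align*}
\end{prop}
{\bf Proof.} The Fourier coefficients of $\psi^w(s)-e^{s\Delta}\Psi$ are summable, so the first limit follows by dominated convergence. Next, $|\pi\mathcal T^nw|\ge1/2$, because $M\subset(1,\infty)^{m_0}$ and $\mu<1/2$. As in the preceding proof, $t\,\mathcal M|u^w(t)-e^{t\Delta}u_0|^2\ge t_0/4$ at $t=\lambda^{2n}t_0$. The second assertion follows. $\hfill\Box$

\medskip
Thus a Reynolds number that is small at all scales and all times does not imply a linear final period of decay. For small $\varepsilon$, the nonlinear effect of each octave is weak. The contributions of $N$ octaves, each of size $N^{-1}$, nevertheless add with the same sign in $\av{f_1^2}_\alpha$.

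By Theorem \ref{KT}, the smallness in Theorem \ref{main} cannot be strengthened to smallness in the Koch--Tataru norm. In fact our $u_0$ does not belong to $BMO^{-1}$. If it did, averaging the Carleson condition over the centre of the ball would give $\int_0^1\mathcal M|e^{t\Delta}u_0|^2dt<\infty$. By self-similarity, however, every interval $[\lambda^{-2n-2},\lambda^{-2n}]$ contributes the same positive amount.

We close with the limits of the result. The attractors belong to the rescaled dynamics of spatially extended flows, which have finite mean energy at positive times but infinite total energy. The perturbations in Theorem \ref{attr} are planar and lie in $X$. A diffeomorphism that is not structurally stable is realized only approximately. We do not treat data that decay at infinity, or the Ruelle--Takens problem for a forced flow in a bounded domain.

\end{document}
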